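# Integral chains determine homotopy types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the functor sending a nilpotent space to its $E_\infty$-coalgebra of integral chains has a left inverse, as a functor of $\infty$-categories. This removes the finite type hypothesis from Mandell's theorem and makes the theorem functorial. We deduce that every connected space, with arbitrary fundamental group, can be reconstructed from its integral chains by a functor that inverts cobar quasi-isomorphisms. This answers a question of Rivera and Zeinalian for flat coalgebras on which the cobar operations converge, and proves the conjecture of Rivera, Wierstra and Zeinalian for flat simplicial coalgebras.

## 1. Introduction

A map of connected dg coalgebras is an *$\Omega$-quasi-isomorphism* if it induces a quasi-isomorphism of cobar constructions. Rivera and Zeinalian [RZ2] showed that the $E_\infty$-coalgebra of singular chains, taken up to $\Omega$-quasi-isomorphism, determines the fundamental group. They asked whether over $\mathbb Z$ it determines the homotopy type, and expected a positive answer under mild conditions.

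### Previous results

* Mandell [Ma] proved that nilpotent spaces **of finite type** are determined by their integral $E_\infty$-cochains, and computed the maps between such cochain algebras.
* Bachmann and Burklund [BB] removed finite type **at one prime**: chains over $\overline{\mathbb F}_p$ are fully faithful on nilpotent $p$-complete spaces. Riedel [Ri] lifted this to Witt vectors.
* Rivera, Wierstra and Zeinalian [RWZ] treated arbitrary fundamental groups **over fields**, using the more rigid simplicial cocommutative coalgebras; see also [RR]. They conjectured the integral statement for simplicial coalgebras. They proved it for zigzags of degreewise projective coalgebras when the **universal covers have finite type**. They also restated the $E_\infty$ question as a conjecture.

Other integral models use extra structure or special classes of coalgebras. They cover finite simply connected spaces [Yu], nilpotent spaces of finite type [Ho], simply connected spaces [BH], $\mathbb Z$-completions [Sm], and homology localizations [St].

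### New results

Let $\mathcal S$ be the $\infty$-category of spaces. Let $\mathrm{Coalg}$ be the $\infty$-category of counital $E_\infty$-coalgebras in the bounded below derived $\infty$-category of $\mathbb Z$, and let $\mathbb Z[X]\in\mathrm{Coalg}$ denote the chains on $X$. A space is *nilpotent* if all its components are. Write $\hat X=\prod_pX^\wedge_p$, and write $\mathcal L$ and $\Omega_b$ for free and based loops.

**Theorem A.** *There are a functor $R:\mathrm{Coalg}\to\mathcal S$ and a natural map $X\to R(\mathbb Z[X])$ which is an equivalence for every nilpotent space $X$. Moreover, for nilpotent $X$ and any space $T$,*
$$\mathrm{Map}_{\mathrm{Coalg}}(\mathbb Z[T],\mathbb Z[X])\simeq \mathrm{Map}\big(T,\;X\times_{\hat X}\mathcal L\hat X\big).$$

Thus two nilpotent spaces are equivalent if and only if their integral chain coalgebras are, with no finiteness assumption. Since $R$ is a functor, the same holds for diagrams of nilpotent spaces, such as group actions and fibrations over a fixed base. Also, $B\mathrm{Aut}(X)$ is a retract of $B\mathrm{Aut}(\mathbb Z[X])$. To my knowledge this functoriality is new even in finite type. It is what gives access to all fundamental groups.

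**Theorem B.** *The functor $X\mapsto\mathbb Z[\Omega_bX]$, from all pointed connected spaces to monoid objects in $\mathrm{Coalg}$, has a left inverse.*

The question of [RZ2] is posed for coalgebras over the surjection operad $\chi$ of [MS, BF]. Recall that $\chi(r)_d$, for $r\ge 1$, has as basis the words of length $r+d$ in the letters $1,\dots,r$ which use every letter and have no two adjacent letters equal. A non-negatively graded $\chi$-coalgebra $C$ is *connected* if $C_0$ is a subcoalgebra isomorphic to the chains on a point. Then $\bar C=C/C_0$ is again a $\chi$-coalgebra. *Flat* means degreewise torsion-free.

Say that $i$ *precedes* $j$ in a word if every occurrence of $i$ lies to the left of every occurrence of $j$. The *depth* of a word is the least $m$ such that its letters can be partitioned into $m$ sets, each totally ordered by this relation.

**Definition.** A connected $\chi$-coalgebra $C$ is *locally finite* if, for each $c\in\bar C$ and each $m$, only finitely many words $u\in\chi(r)_d$ (with $r,d$ varying) of depth at most $m$ and with $d-r\le m$ satisfy $u(c)\neq0$ in $\bar C^{\otimes r}$.

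This is automatic if $C_1=0$. It also holds for the normalized chains $C(S)$ of a reduced simplicial set $S$, and for those of any connected simplicial cocommutative coalgebra (Lemma 4.1).

**Theorem C.** *There is a functor $\mathcal R$ from flat, locally finite, connected $\chi$-coalgebras to pointed spaces which sends $\Omega$-quasi-isomorphisms to equivalences and satisfies $\mathcal R(C(S))\simeq|S|$, naturally in the reduced Kan complex $S$.*

**Corollary D.** *For arbitrary reduced Kan complexes $S$ and $S'$, the following are equivalent.*

1. *$S$ and $S'$ are homotopy equivalent.*
2. *$C(S)$ and $C(S')$ are joined by a zigzag of $\Omega$-quasi-isomorphisms of flat, locally finite, connected $\chi$-coalgebras.*
3. *$\mathbb ZS$ and $\mathbb ZS'$ are joined by a zigzag of $\Omega$-quasi-isomorphisms of flat connected simplicial cocommutative coalgebras.*

The equivalence (1)⇔(2) answers the question of [RZ2], and (1)⇔(3) is the conjecture of [RWZ]. There are no hypotheses on the spaces, but two are made on the coalgebras in the zigzags.

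* Flatness ensures that tensor products are derived. It is weaker than the projectivity assumed in the theorem of [RWZ].
* Local finiteness extends an assumption implicit in [RZ2]. There the coproduct on $\Omega C$ is the sum of the infinitely many depth two operations $(1,2,1,3,\dots,1,r,1)$, and this sum must be finite on each element. We require the same of the series that make this coproduct coherently cocommutative.

Section 6 shows that for general $E_\infty$-operads the statement is false if no finiteness condition is imposed. I do not know how far the condition can be weakened for $\chi$ itself.

### The main idea

As in [Ma], we want to glue rational and $p$-adic information. The space of $\mathbb Z_p$-points of $\mathbb Z[X]$ is too large: it is $\mathcal LX^\wedge_p$. The space of $W(\overline{\mathbb F}_p)$-points is correct, but it has no evident map to the $\mathbb Q_p$-points, where the gluing must take place. We construct such a map, naturally in the coalgebra, using the ring $\mathbb Q_p[x]$ with Frobenius $x\mapsto x+1$. This ring plays the role of a period ring in the sense of Fontaine.

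## 2. Points of a coalgebra

Let $\mathcal D$ be the bounded below derived $\infty$-category of $\mathbb Z$, graded homologically. As in [BB], we control limits of coalgebras with pro-objects, which we use in dual form. Working in a larger universe, put
$$\mathcal V=\mathrm{Ind}(\mathcal D^{op})=\mathrm{Fun}^{\mathrm{exact}}(\mathcal D,\mathrm{Sp}).$$
This is a stable, presentably symmetric monoidal $\infty$-category, with pointwise limits and colimits. The Yoneda embedding $M\mapsto M^\vee=\hom(M,-)$ is symmetric monoidal, and $\hom(M^\vee,\Lambda)=\Lambda(M)$.

Call $\Lambda\in\mathcal V$ *bounded* if its values are small and, for some integer $d$, it sends connective complexes to $d$-connective spectra. Call it *rational* if its values are rational spectra. A bounded functor preserves geometric realizations of connective complexes, as one sees by comparing skeleta. It also sends $\bigoplus M_n$ to $\bigoplus\Lambda(M_n)\simeq\prod\Lambda(M_n)$ when the connectivity of $M_n$ tends to infinity.

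For a commutative algebra $\Lambda$ in $\mathcal V$ and $C\in\mathrm{Coalg}$, define
$$P_\Lambda(C)=\mathrm{Map}_{\mathrm{CAlg}(\mathcal V)}(C^\vee,\Lambda),\qquad P_\Lambda(X)=P_\Lambda(\mathbb Z[X]).$$
This construction preserves limits in $\Lambda$. Since $P_\Lambda(*)=*$, there is a natural map $X\to P_\Lambda(X)$. The bar resolution for the free algebra monad $\mathrm{Sym}$ gives
$$\mathrm{Map}_{\mathrm{CAlg}(\mathcal V)}(A,\Lambda)\simeq\mathrm{Tot}\;\mathrm{Map}_{\mathcal V}(\mathrm{Sym}^{\circ\bullet}A,\Lambda).\tag{2.1}$$
In particular $P_\Lambda(C)$ is small when $\Lambda$ is bounded.

Duality on perfect complexes extends to a symmetric monoidal functor $D(\mathbb Z)\to\mathcal V$, $N\mapsto N\otimes-$. So a connective $E_\infty$-$\mathbb Z$-algebra $A$ defines a bounded algebra in $\mathcal V$, which we also call $A$. Base change induces a symmetric monoidal functor $\mathcal V\to\mathrm{Ind}(D(A)^{op})$ whose right adjoint sends the unit to this algebra. Hence
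$$P_A(C)\simeq\mathrm{Map}_{A\text{-coalgebras}}(A,A\otimes C).\tag{2.2}$$

**Lemma 2.1.** *Let $\mathcal T$ be the class of bounded objects of $\mathcal V$, or the class of bounded rational objects. Let $f$ be a map in $\mathrm{CAlg}(\mathcal V)$ such that $\hom(f,\Lambda')$ is an equivalence for all $\Lambda'\in\mathcal T$. Then $\mathrm{Map}_{\mathrm{CAlg}(\mathcal V)}(f,\Lambda)$ is an equivalence for every algebra $\Lambda$ whose underlying object is in $\mathcal T$.*

*Proof.* Consider the class of maps in $\mathcal V$ inverted by $\hom(-,\Lambda')$ for all $\Lambda'\in\mathcal T$. It is closed under colimits. We have $\hom(M^\vee\otimes A,\Lambda')=\hom(A,\Lambda'(M\otimes-))$ and $\Lambda'(M\otimes-)\in\mathcal T$. So the class is closed under tensoring with each $M^\vee$, hence with every object. It is therefore preserved by $\mathrm{Sym}$. Apply (2.1). ∎

For connective $N\in\mathcal D$, the adjunction counit $\mathbb Z[\Omega^\infty N]\to N$ induces a map
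$$\iota_\Lambda:P_\Lambda(\Omega^\infty N)\to\Omega^\infty\Lambda(N),$$
natural in $\Lambda$. Its restriction to $\Omega^\infty N$ is induced by the unit $N\to\Lambda(N)$.

**Proposition 2.2.** *Let $\Lambda$ be a bounded commutative algebra.*

*(a) $P_\Lambda$ preserves fibre sequences $F\to E\to K$ with $K$ simply connected.*

*(b) If $X$ maps to a tower $(X_j)$ and the connectivity of $X\to X_j$ tends to infinity, then $P_\Lambda(X)\simeq\lim P_\Lambda(X_j)$.*

*(c) If $\Lambda$ is rational and $N$ is $2$-connective, then $\iota_\Lambda$ is an equivalence.*

*Proof.* (a) The pushout of $\mathbb Z^\vee\leftarrow\mathbb Z[K]^\vee\to\mathbb Z[E]^\vee$ in $\mathrm{CAlg}(\mathcal V)$ is the realization of $\mathbb Z[E\times K^\bullet]^\vee$, where $E\times K^\bullet$ is the geometric cobar construction. By Lemma 2.1 it suffices to show that
$$\Lambda'(\mathbb Z[F])\to\mathrm{Tot}\,\Lambda'(\mathbb Z[E\times K^\bullet])$$
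is an equivalence for every bounded $\Lambda'$.

The Eilenberg–Moore theorem in homology, which needs no finiteness assumption, gives $\mathbb Z[F]\simeq\mathrm{Tot}\,\mathbb Z[E\times K^\bullet]$ [EM, Dw]. The fibre of $\mathrm{Tot}_s\to\mathrm{Tot}_{s-1}$ is $\Sigma^{-s}\mathbb Z[E]\otimes\tilde{\mathbb Z}[K]^{\otimes s}$, which is $s$-connective. So the connectivity of $\mathbb Z[F]\to\mathrm{Tot}_s$ tends to infinity. The claim follows because $\Lambda'$ is bounded and commutes with the finite limits $\mathrm{Tot}_s$.

(b) Apply Lemma 2.1 to $\mathrm{colim}\,\mathbb Z[X_j]^\vee\to\mathbb Z[X]^\vee$.

(c) Apply Lemma 2.1 to $\mathrm{Sym}(N^\vee)\to\mathbb Z[\Omega^\infty N]^\vee$. We must show that
$$\theta_N:\Lambda'(\mathbb Z[\Omega^\infty N])\to\prod_{n\ge0}\Lambda'(N^{\otimes n})^{h\Sigma_n}$$
is an equivalence for every bounded rational $\Lambda'$. The product is also a sum, and rational homotopy fixed points are also homotopy orbits. So both sides preserve geometric realizations of $2$-connective complexes. By the Dold–Kan correspondence we may therefore assume that $N=F[2]$, with $F$ a free abelian group.

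The homology of $K(F,2)$ is concentrated in even degrees, and the iterated diagonal identifies $H_{2n}$ with the free abelian group $D_n=(F^{\otimes n})^{\Sigma_n}$. In finite rank this is dual to the polynomial cohomology ring, and the general case follows by filtered colimits. Thus $\mathbb Z[K(F,2)]\simeq\bigoplus D_n[2n]$. On homotopy groups, $\theta_N$ is the sum of the maps
$$\pi_*\Lambda'(D_n[2n])\to\big(\pi_*\Lambda'(F^{\otimes n}[2n])\big)^{\Sigma_n}$$
induced by inclusion. The norm $F^{\otimes n}\to D_n$, divided by $n!$, induces an inverse. ∎

For a component $X_\alpha$ of $X$, let $e_\alpha\in H^0(X;\mathbb Z)$ be its characteristic function. A point $y\in P_\Lambda(X)$ sends $e_\alpha$ to an idempotent $y(e_\alpha)$ of the ring $\pi_0\Lambda(\mathbb Z)$.

**Lemma 2.3.** *The map $P_\Lambda(X_\alpha)\to P_\Lambda(X)$ is the inclusion of the components on which $y(e_\alpha)=1$. If $A$ is an ordinary local ring, then $P_A(X)=\coprod_\alpha P_A(X_\alpha)$.*

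*Proof.* The algebra $\mathbb Z[X_\alpha]^\vee$ is the factor of $\mathbb Z[X]^\vee$ obtained by inverting $e_\alpha$. This gives the first claim. A point $y\in P_A(X)$ has an underlying class in $H_0(X;A)=\bigoplus_\alpha A$. Its coordinates $y(e_\alpha)$ are orthogonal idempotents with sum $1$, so exactly one of them equals $1$. ∎

Let $k=\overline{\mathbb F}_p$. We use the following two theorems.

* [BB, Theorem 1.2]. The functor $k[-]$ from nilpotent $p$-complete spaces to $E_\infty$-coalgebras over $k$ is fully faithful.
* [Ri, Theorem C]. For connected $X$, the coalgebra $k[X]$ is formally étale. This means that, for every connective $k$-module $M$ and connective $k$-coalgebra $B$, base change to the split square-zero extension $k\oplus M$ is an equivalence on the space of coalgebra maps from $B$ to $k[X]$.

**Proposition 2.4.** *For nilpotent $X$, the map $X\to\lim_nP_{W_n(k)}(X)$ is a $p$-completion.*

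*Proof.* By Lemma 2.3 we may assume that $X$ is connected. The space $X^\wedge_p$ is nilpotent and $p$-complete, and $k[X]\simeq k[X^\wedge_p]$ [BK]. So (2.2) and the first theorem give $P_k(X)\simeq X^\wedge_p$. The second theorem, with $B=k$, gives $P_k(X)\simeq P_{k\oplus k[1]}(X)$.

The map $W_{n+1}(k)\to W_n(k)$ is a square-zero extension by $k$. Hence $W_{n+1}(k)\simeq W_n(k)\times_{k\oplus k[1]}k$ as $E_\infty$-$\mathbb Z$-algebras [HA, §7.4.1]. Since $P$ preserves this pullback, $P_{W_{n+1}(k)}(X)\to P_{W_n(k)}(X)$ is an equivalence. ∎

## 3. The period map

### Coefficients

Form the following limits and tensor products in $\mathrm{CAlg}(\mathcal V)$:
$$\mathbb O=\prod_p\lim_n\mathbb Z/p^n,\qquad \mathbb W=\prod_p\lim_nW_n(\overline{\mathbb F}_p),$$
$$\mathbb A=\mathbb Q\otimes\mathbb O,\qquad\mathbb B=\mathbb Q[x]\otimes\mathbb O,\qquad\mathbb K=\mathbb Q\otimes\mathbb W.$$
For example, $\mathbb O(M)$ is the derived completion $\hat M=\prod_pM^\wedge_p$, and $\mathbb A(M)=\mathbb Q\otimes\hat M$. All five algebras are bounded, and the last three are rational. The arithmetic square for complexes says that $\mathbb Z\simeq\mathbb Q\times_{\mathbb A}\mathbb O$.

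Let $G$ be an infinite cyclic group with generator $\varphi$. It acts on $\mathbb W$ and $\mathbb K$ by the Witt vector Frobenius, on $\mathbb B$ by $x\mapsto x+1$, and trivially on $\mathbb O$ and $\mathbb A$.

The map $\varphi-1$ is surjective on $W(\overline{\mathbb F}_p)$. For each $p$, fix an element $\xi_p$ with $\varphi\xi_p=\xi_p+1$. The equivariant ring maps $\mathbb Z[x]\to W_n(\overline{\mathbb F}_p)$, $x\mapsto\xi_p$, induce a map $\mathbb B\to\mathbb K$. We obtain a commutative $G$-equivariant diagram
$$\begin{array}{ccccc}\mathbb O&&\longrightarrow&&\mathbb W\\ \downarrow&&&&\downarrow\\ \mathbb A&\to&\mathbb B&\to&\mathbb K.\end{array}\tag{3.1}$$
Setting $x=0$ gives a non-equivariant retraction $\mathbb B\to\mathbb A$.

**Lemma 3.1.** *The maps $\mathbb O\to\mathbb W^{hG}$ and $\mathbb A\to\mathbb B^{hG}\to\mathbb K^{hG}$ are equivalences.*

*Proof.* Homotopy fixed points are the fibre of $\varphi-1$, so they commute with limits and with tensoring by an object with trivial action. On $W_n(\overline{\mathbb F}_p)$, the map $\varphi-1$ is surjective with kernel $\mathbb Z/p^n$. This gives $\mathbb W^{hG}=\mathbb O$ and $\mathbb K^{hG}=\mathbb A$. On $\mathbb Q[x]$ it is surjective with kernel $\mathbb Q$. This gives $\mathbb B^{hG}=\mathbb A$. ∎

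### The functor $R$

Let $\mathcal U\subset\mathrm{Fun}(BG,\mathcal S)$ be the full subcategory generated under colimits by the point. The point is compact because $BG$ is a finite complex. So $\mathcal U$ is presentable, and its inclusion has a right adjoint $\Gamma$. This functor has two properties.

* If $Y$ has trivial action, then $Y\in\mathcal U$, so $\Gamma Y\simeq Y$.
* If $f^{hG}$ is an equivalence, then so is $\Gamma f$. Indeed, the $G$-spaces $T$ for which $\mathrm{Map}_G(T,f)$ is an equivalence include the point and are closed under colimits.

Since $P_\Lambda(C)^{hG}=P_{\Lambda^{hG}}(C)$, Lemma 3.1 shows that $\Gamma P_{\mathbb B}(C)\to\Gamma P_{\mathbb K}(C)$ is an equivalence for every $C$. We obtain a natural equivariant map
$$\ell:\ \Gamma P_{\mathbb W}(C)\to\Gamma P_{\mathbb K}(C)\xleftarrow{\ \simeq\ }\Gamma P_{\mathbb B}(C)\to P_{\mathbb B}(C).$$
Now forget the action and set $x=0$. The result is the *period map*
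$$\mathrm{per}:\Gamma P_{\mathbb W}(C)\to P_{\mathbb A}(C).$$
Define
$$R(C)=P_{\mathbb Q}(C)\times_{P_{\mathbb A}(C)}\Gamma P_{\mathbb W}(C).$$

Applying $\Gamma P$ to (3.1) shows that the composite
$$P_{\mathbb O}=\Gamma P_{\mathbb O}\to\Gamma P_{\mathbb W}\xrightarrow{\ \mathrm{per}\ }P_{\mathbb A}$$
is naturally homotopic to the map induced by $\mathbb O\to\mathbb A$. As $P_{\mathbb Z}=P_{\mathbb Q}\times_{P_{\mathbb A}}P_{\mathbb O}$, we get a natural equivalence
$$P_{\mathbb Z}(C)\simeq R(C)\times_{\Gamma P_{\mathbb W}(C)}P_{\mathbb O}(C).\tag{3.2}$$
Write $R(X)=R(\mathbb Z[X])$, and let $\eta_X$ be the composite $X\to P_{\mathbb Z}(X)\to R(X)$.

### Proof of Theorem A

Let $X$ be nilpotent. The map of Proposition 2.4 is equivariant for the trivial action on $X$. By the universal property of $p$-completion, it induces a natural equivariant equivalence $\hat X\simeq P_{\mathbb W}(X)$, where $G$ acts trivially on $\hat X$. Hence $\Gamma P_{\mathbb W}(X)=P_{\mathbb W}(X)$, and on nilpotent spaces
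$$R=P_{\mathbb Q}\times_{P_{\mathbb A}}P_{\mathbb W}.\tag{3.3}$$

*Step 1: $X=K(F,n)$, with $F$ free abelian and $n\ge2$.* By Proposition 2.2(c), the spaces $P_\Lambda(X)$ for $\Lambda=\mathbb Q,\mathbb A,\mathbb B,\mathbb K$ are Eilenberg–Mac Lane spaces in degree $n$. Their homotopy groups are, respectively,
$$F_{\mathbb Q},\qquad\hat F_{\mathbb Q},\qquad\hat F_{\mathbb Q}[x],\qquad\mathbb W(F)_{\mathbb Q},$$
where the subscript denotes tensoring with $\mathbb Q$. Also $P_{\mathbb W}(X)=K(\hat F,n)$.

The group $\mathbb W(F)=\prod_p\lim_jF\otimes W_j(\overline{\mathbb F}_p)$ contains $\hat F$ and has no nonzero divisible subgroup. The homomorphism $\pi_n\iota_{\mathbb W}:\hat F\to\mathbb W(F)$ agrees with the inclusion on $F$. Since $\hat F/F$ is divisible, it equals the inclusion.

The homomorphism $\pi_n\ell:\hat F\to\hat F_{\mathbb Q}[x]$ is equivariant. Its values are therefore invariant under $x\mapsto x+1$, so they are constant polynomials. Its composite with the map to $\mathbb W(F)_{\mathbb Q}$ is the canonical map, by the previous paragraph. Since $\hat F_{\mathbb Q}\to\mathbb W(F)_{\mathbb Q}$ is injective, $\pi_n(\mathrm{per})$ is the canonical map $\hat F\to\hat F_{\mathbb Q}$.

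The exact sequence
$$0\to F\to F_{\mathbb Q}\oplus\hat F\to\hat F_{\mathbb Q}\to0$$
now shows that $R(X)=K(F,n)$, with $\pi_nR(X)$ mapping isomorphically onto $F\subset\pi_nP_{\mathbb Q}(X)$. The group $\pi_nX$ maps isomorphically onto the same subgroup. So $\eta_X$ is an equivalence.

*Step 2: $X$ connected.* By (3.3), on nilpotent spaces $R$ preserves the limits in Proposition 2.2(a) and (b). Let $0\to F_1\to F_0\to A\to0$ be a free resolution of an abelian group. Then $K(A,n)$ is the fibre of $K(F_1,n+1)\to K(F_0,n+1)$, so $\eta$ is an equivalence on $K(A,n)$ for all $n\ge1$.

The Postnikov tower of $X$ has a refinement $(X_j)$ with $X_0=*$, in which $X_{j+1}$ is the fibre of a map $X_j\to K(A_j,n_j)$ with $n_j\ge2$. By induction $\eta$ is an equivalence on each $X_j$. Passing to the limit, it is an equivalence on $X$.

*Step 3: general nilpotent $X$.* By Lemma 2.3 and (3.3), the spaces $R(X_\alpha)$ are pairwise disjoint unions of components of $R(X)$. We show that they cover it.

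Take a point of $R(X)$, with coordinates $a\in P_{\mathbb Q}(X)$ and $y\in P_{\mathbb W}(X)$. Choose $\alpha$ with $a(e_\alpha)=1$. Then $\ell(y)(e_\alpha)$ is an idempotent of $\hat{\mathbb Z}_{\mathbb Q}[x]$ with value $1$ at $x=0$. Idempotents of a polynomial ring are constant, so it equals $1$. Thus $y(e_\alpha)\in\prod_pW(\overline{\mathbb F}_p)$ becomes $1$ after rationalization. This ring is torsion-free, so $y(e_\alpha)=1$ and the point lies in $R(X_\alpha)$. Hence $\eta_X$ is an equivalence.

*Step 4: mapping spaces.* Lemma 3.1 gives $P_{\mathbb O}(X)=\hat X^{hG}=\mathcal L\hat X$. So (3.2) becomes $P_{\mathbb Z}(X)\simeq X\times_{\hat X}\mathcal L\hat X$. The coalgebra $\mathbb Z[T]$ is the colimit of the constant diagram $\mathbb Z$ indexed by $T$. Therefore $\mathrm{Map}(\mathbb Z[T],\mathbb Z[X])=\mathrm{Map}(T,P_{\mathbb Z}(X))$. ∎

### Proof of Theorem B

Products in $\mathrm{Coalg}$ are tensor products, and a monoid object is a simplicial object $H_\bullet$ with $H_0=\mathbb Z$ satisfying the Segal condition. Send it to the realization $|R(H_\bullet)|$, pointed by $R(H_0)=*$.

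For a pointed connected space $X$, let $N_\bullet X$ be the Čech nerve of $*\to X$. Then $N_nX=(\Omega_bX)^n$, and the monoid $\mathbb Z[\Omega_bX]$ is $\mathbb Z[N_\bullet X]$. Loop spaces are nilpotent, so Theorem A gives natural equivalences
$$|R(\mathbb Z[N_\bullet X])|\simeq|N_\bullet X|\simeq X.\qquad∎$$

## 4. The cobar construction as an $E_\infty$-bialgebra

We now make $\Omega C$ into a monoid in $\mathrm{Coalg}$. For bar constructions of algebras, such structures are due to Fresse [Fr], following Baues and Kadeishvili [Ka]. We follow Fresse's strategy of lifting the structure from the strictly commutative case. The additional issue here is convergence: we need formulas that preserve the *uncompleted* cobar construction, because completing it loses the fundamental group.

**Lemma 4.1.** *A connected $\chi$-coalgebra with $C_1=0$ is locally finite. The normalized chains of a simplicial cocommutative coalgebra $A$ with $A_0=\mathbb Z$ naturally form a locally finite $\chi$-coalgebra. On an element of degree $n$ of the latter, a word acts by zero in $\bar C$ if it has more than $n$ letters totally ordered by precedence.*

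*Proof.* Suppose $C_1=0$ and $u(c)\ne0$. Then $|c|+d\ge2r$, so $d-r\le m$ forces $r\le|c|+m$. Only finitely many words satisfy these bounds.

Recall the action on an $n$-simplex [BF, §2.2]. A word $u$ gives a signed sum, over $0=n_0\le\dots\le n_{r+d}=n$, of tensor products of $r$ faces. The $i$-th face is spanned by the intervals $[n_{j-1},n_j]$ with $u(j)=i$.

For $a\in A_n$, apply these $r$ faces to the $r$ factors of the iterated coproduct of $a$. This defines a $\chi$-coalgebra structure. Indeed, the equivariant chain maps
$$C(\Delta^n)^{\otimes r}\to C(A)^{\otimes r},\qquad\theta_1\otimes\dots\otimes\theta_r\mapsto\sum\theta_1^*a_{(1)}\otimes\dots\otimes\theta_r^*a_{(r)}$$
carry the required identities for $\Delta^n$ to those for $a$.

If $i$ precedes $i'$, the last vertex of the $i$-th face is at most the first vertex of the $i'$-th. A face contributing to $\bar C$ has its first vertex strictly before its last. This proves the last assertion. It also gives $r\le mn$ for a word of depth at most $m$ that acts nontrivially, which implies local finiteness. ∎

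### Universal formulas

Let $\mathcal X\to\mathcal Y$ be the operadic shift of the augmentation $\chi\to\mathrm{Com}$, in arities at least one, chosen so that $s^{-1}\bar C$ is an $\mathcal X$-coalgebra. A word in $\chi(r)_d$ has degree $d-r+1$ in $\mathcal X(r)$.

For $\mathcal O=\mathcal X$ or $\mathcal Y$, let $V$ be the universal $\mathcal O$-coalgebra. It generates a symmetric monoidal dg category with
$$\mathrm{Hom}(V^{\otimes p},V^{\otimes q})=\bigoplus_{f:\{1,\dots,q\}\twoheadrightarrow\{1,\dots,p\}}\ \bigotimes_{i=1}^p\mathcal O(f^{-1}(i)).$$
Call $p$ the *weight* of $V^{\otimes p}$. Morphisms never lower weight. We may therefore adjoin formal sums with finitely many summands of each weight, and allow all matrices as morphisms. Each entry of a composite is then a finite sum.

Let $\mathbf U=\bigoplus_{p\ge0}V^{\otimes p}$ be the universal cobar construction. Its product $\mu$ is concatenation. Its differential is twisted by the derivation $\delta$ given on $V$ by the binary coproduct $\pm(1,2)$. The complexes
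$$\mathcal E_{\mathcal O}(m)=\mathrm{Hom}(\mathbf U,\mathbf U^{\otimes m}),\qquad m\ge0,$$
form a dg operad. Its differential is $\partial+[\delta,-]$, where $\partial$ comes from $\mathcal O$.

For $\mathcal O=\mathcal Y$, let $\nabla_m:\mathbf U\to\mathbf U^{\otimes m}$ be the algebra map for which $V$ is primitive. The transposition acts on $\mathcal Y(2)$ by $-1$, so $\delta|_V$ is primitive and $\nabla_m$ is a chain map. The $\nabla_m$ define a map from the unital commutative operad to $\mathcal E_{\mathcal Y}$.

Now take $\mathcal O=\mathcal X$. A summand $V^{\otimes q_1}\otimes\dots\otimes V^{\otimes q_m}$ of $\mathbf U^{\otimes m}$ divides the output letters into $m$ consecutive *blocks*. Call a basis element $(f;u_1,\dots,u_p)$ with this target *admissible* if, whenever $j<j'$ lie in the same block, one of the following holds:

* $f(j)<f(j')$;
* $f(j)=f(j')$, and $j$ precedes $j'$ in the word $u_{f(j)}$.

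Let $\mathcal A(m)\subset\mathcal E_{\mathcal X}(m)$ consist of the matrices whose entries are linear combinations of admissible elements.

**Lemma 4.2.** *$\mathcal A$ is a dg suboperad, and $\Omega C$ is naturally an $\mathcal A$-coalgebra for every locally finite $C$.*

*Proof.* The differential of $\chi$ deletes single occurrences of letters, which preserves precedence. A composite $u\circ_iv$ is a signed sum of words obtained by cutting $v$ into consecutive segments, overlapping at their endpoints, and substituting these in order for the occurrences of $i$. Precedence relations in $u$ and in $v$ persist, and the letters of $v$ inherit those of $i$. Hence admissibility is preserved by $\partial$ and by operadic composition. It is also preserved by permuting blocks, and the identity and $\delta$ are admissible. This proves the first claim.

Apply an element of $\mathcal A(m)$ of degree $e$ to $v_1\otimes\dots\otimes v_p\in\Omega C$. Every word $u_i$ that occurs has depth at most $m$. In a nonzero term, the degrees in $\mathcal X$ satisfy $|u_i|\ge-|v_i|$ and $\sum|u_i|=e$, so each $|u_i|$ is bounded above. By local finiteness only finitely many terms are nonzero. ∎

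Let $M(w)$ be the admissible subcomplex of $\bigoplus_{q_1+\dots+q_m=w}\mathcal X(w)$, with differential $\partial$. It consists of the admissible maps from $V$ to the weight $w$ part of $\mathbf U^{\otimes m}$.

**Lemma 4.3.** *The map $M(w)\to\bigoplus_{q_1+\dots+q_m=w}\mathcal Y(w)$ is surjective, and its kernel $J(w)$ is contractible.*

*Proof.* We adapt the usual contraction of $\chi$ [MS]. Fix the blocks, and let $Q\subset\chi(w)$ be spanned by the words in which each letter precedes the later letters of its block. It suffices to show that the augmentation $Q\to\mathbb Z$ is a quasi-isomorphism, because a bounded below acyclic complex of free abelian groups is contractible. This is clear for $w=1$.

For $w>1$, let $i$ be the first letter of a nonempty block. Let $Q'\subset Q$ be the subcomplex spanned by the words that begin with $i$ and contain no other $i$. It is isomorphic to the corresponding complex on $w-1$ letters.

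The quotient $Q/Q'$ has a basis consisting of the words $v$ and $iv$, where $v$ runs through the words of $Q$ not beginning with $i$. Filter it by the length of $v$. In the associated graded complex the differential is $iv\mapsto\pm v$. Thus $Q/Q'$ is acyclic, and we conclude by induction. ∎

### A Hopf operad

Let $K$ be a counital dg coalgebra. A degree zero linear map $a:K\to\mathcal E_{\mathcal X}(m)$ is *multiplicative* if
$$a(k)\circ1=\epsilon(k)1,\qquad a(k)\circ\mu=\sum\mu\circ\big(a(k')\otimes a(k'')\big).\tag{4.1}$$
Since $\mathbf U$ is a tensor algebra, a multiplicative map is freely determined by its restriction to $V$. Let $a_w$ be the weight $w$ component of that restriction. By the definition of admissibility, $a$ lands in $\mathcal A(m)$ exactly when each $a_w$ lands in $M(w)$.

Call $a$ *good* if it is a multiplicative chain map $K\to\mathcal A(m)$ whose image in $\mathcal E_{\mathcal Y}(m)$ is $k\mapsto\epsilon(k)\nabla_m$.

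**Lemma 4.4.** *Let $K\subset L$ be dg coalgebras with $L/K$ degreewise free. Every good map on $K$ extends to a good map on $L$.*

*Proof.* For a multiplicative map $a:L\to\mathcal A(m)$, let $D$ be its differential in the complex $\mathrm{Hom}(L,\mathcal A(m))$. Let $D_w:L\to M(w)$ be the components of the restriction of $D$ to $V$. Differentiating (4.1) gives $D(k)\circ1=0$ and
$$D(k)\circ\mu=\sum\mu\circ\big(D(k')\otimes a(k'')\pm a(k')\otimes D(k'')\big).$$
So if $D_v=0$ for all $v<w$, then $D$ raises weight by at least $w-1$. In particular $a$ is a chain map if all $D_w$ vanish. Since $\delta$ raises weight by one,
$$D_w=\partial a_w+(\text{terms involving only }a_1,\dots,a_{w-1}),$$
where $\partial$ is now the differential of $\mathrm{Hom}(L,M(w))$.

Choose linear maps $a_w:L\to M(w)$ that extend the given ones and lift the components of $\epsilon\nabla_m$. This is possible by Lemma 4.3 and the freeness of $L/K$. We correct these maps by induction on $w$.

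Suppose that $D_v=0$ for $v<w$. The map $D_w$ vanishes on $K$ and has zero image over $\mathcal Y$. So it lies in $\mathrm{Hom}(L/K,J(w))$. Consider the weight $w$ component on $V$ of the identity $\partial D+[\delta,D]=0$. The term $\delta D_{w-1}$ is zero, and $D\delta$ lands in weights at least $w+1$. Hence $\partial D_w=0$.

Since $J(w)$ is contractible, $D_w=\partial b$ for some $b:L/K\to J(w)$. Replacing $a_w$ by $a_w-b$ makes $D_w$ vanish and leaves the lower components unchanged. ∎

A *Hopf operad* is an operad in counital dg coalgebras. Coalgebras over a Hopf operad are closed under tensor products, by means of its diagonal.

**Proposition 4.5.** *There is a non-negatively graded, degreewise free Hopf operad $\mathcal P$ with the following properties.*

1. *The counit $\mathcal P(m)\to\mathbb Z$ is a quasi-isomorphism for all $m\ge0$.*
2. *For locally finite $C$, the complex $\Omega C$ is naturally a $\mathcal P$-coalgebra. Its product, unit and augmentation are maps of $\mathcal P$-coalgebras.*

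*Proof.* We construct Hopf operads $\mathcal P_j$ with operad maps $\mathcal P_j\to\mathcal A$ that are good in each arity. Let $\mathcal P_0$ be the trivial operad.

Given $\mathcal P_j$, let $L_j(m)\supset\mathcal P_j(m)$ be the cone on the coalgebra $\mathcal P_j(m)$. It is obtained from $\mathcal P_j(m)\otimes C(\Delta^1)$ by collapsing one end to $\mathbb Z$ along the counit. Its counit is a quasi-isomorphism, and its cone point is group-like. By Lemma 4.4 the good map on $\mathcal P_j(m)$ extends to $L_j(m)$.

Let $\mathcal P_{j+1}$ be the pushout of dg operads
$$\mathcal P_j\leftarrow\mathrm{Free}(\mathcal P_j)\to\mathrm{Free}(L_j),$$
where $\mathrm{Free}$ is the free symmetric operad on a sequence of complexes. The diagonals and counits of $\mathcal P_j$ and $L_j$ extend uniquely to a Hopf structure on $\mathcal P_{j+1}$. The induced map to $\mathcal A$ is good, because (4.1) and the condition over $\mathcal Y$ are preserved by operadic compositions and permutations.

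As a graded operad, $\mathcal P_{j+1}$ is obtained from $\mathcal P_j$ by freely adjoining a sequence of non-negatively graded free abelian groups. So $\mathcal P=\mathrm{colim}\,\mathcal P_j$ is degreewise free. Property (1) holds because $\mathcal P_j(m)\to\mathcal P_{j+1}(m)$ factors through $L_j(m)$. Property (2) follows from Lemma 4.2 and (4.1). For the augmentation we also use that operations never lower weight. ∎

We record how to pass from such coalgebras to $\mathrm{Coalg}$.

**Lemma 4.6.** *There is a functor from flat, bounded below $\mathcal P$-coalgebras to $\mathrm{Coalg}$ which preserves underlying complexes. The coproduct is represented by any element of $\mathcal P(2)_0$ with counit $1$.*

*Proof.* Let $\mathbf P$ be the symmetric monoidal dg category whose objects are finite sets, with
$$\mathbf P(I,J)=\bigoplus_{f:J\to I}\bigotimes_{i\in I}\mathcal P(f^{-1}(i)).$$
The counit gives a symmetric monoidal quasi-equivalence $\mathbf P\to\mathbb Z[\mathrm{Fin}^{op}]$. Extension of scalars is therefore a symmetric monoidal equivalence $D(\mathbf P)\simeq D(\mathbb Z[\mathrm{Fin}^{op}])$. Here each side is the localization at quasi-isomorphisms of the category of cofibrant dg presheaves, with Day convolution.

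A flat $\mathcal P$-coalgebra $H$ defines a symmetric monoidal dg functor $I\mapsto H^{\otimes I}$ on $\mathbf P$. Its extension by coends is a symmetric monoidal functor from cofibrant presheaves to flat complexes. It preserves quasi-isomorphisms, since these are homotopy equivalences in the source. Localizing and composing with the Yoneda embedding gives a symmetric monoidal functor
$$\mathrm{Fin}^{op}\to D(\mathbb Z[\mathrm{Fin}^{op}])\simeq D(\mathbf P)\to D(\mathbb Z).$$
Such a functor is an $E_\infty$-coalgebra. It has the stated underlying complex and coproduct, and the construction is natural in $H$. ∎

Let $C$ be flat and locally finite. By Proposition 4.5, the bar construction $[n]\mapsto(\Omega C)^{\otimes n}$ of the augmented algebra $\Omega C$ is a simplicial $\mathcal P$-coalgebra. Lemma 4.6 turns it into a simplicial object $B_\bullet(C)$ of $\mathrm{Coalg}$. By flatness, $B_\bullet$ sends $\Omega$-quasi-isomorphisms to equivalences.

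## 5. Proof of Theorem C

We use Rivera and Zeinalian's extension of Adams' theorem ([RZ1]; [RZ2, §§3.1–3.2]). For reduced Kan complexes $S$ there is a natural equivalence of dg algebras
$$\Omega C(S)\simeq\mathbb Z[\Omega_b|S|].\tag{5.1}$$
On $H_0$ it sends the generator $[\sigma]$ of a $1$-simplex $\sigma$ to $\sigma-1\in\mathbb Z[\pi_1S]$, up to a fixed sign convention.

**Proposition 5.1.** *For reduced Kan complexes $S$ there is a natural equivalence $B_\bullet(C(S))\simeq\mathbb Z[N_\bullet|S|]$ of simplicial objects in $\mathrm{Coalg}$.*

*Proof.* We first identify $H_0$. A cone point in $\mathcal P(2)$ is group-like. It therefore gives a natural dg algebra map $\nabla:\Omega C(S)\to\Omega C(S)^{\otimes2}$, and it acts factorwise on tensor powers.

Let $\sigma$ be a $1$-simplex. By Lemma 4.1, only blocks of size at most one contribute to $\nabla[\sigma]$. The weight one terms are those of $\nabla_2$, because $\mathcal X(1)=\mathcal Y(1)$. Every element of $\pi_1S$ is represented by a $1$-simplex. So there is an integer $c$, independent of $S$, such that for all $g\in\pi_1S$ the element $y=g-1$ satisfies
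$$\nabla y=y\otimes1+1\otimes y+c\,y\otimes y.$$
Equivalently,
$$\nabla g=c\,g\otimes g+(1-c)(g\otimes1+1\otimes g-1\otimes1).$$
Take $\pi_1S$ to be free on $g$ and $h$. The coefficient of $g\otimes h$ is $0$ in $\nabla(gh)$ and $(1-c)^2$ in $\nabla(g)\nabla(h)$. Hence $c=1$. Thus the $H_0$ of each side of the proposition is naturally the simplicial coalgebra spanned by the nerve of $\pi_1S$.

By (5.1), both sides invert weak equivalences. They therefore define functors on the $\infty$-category $\mathcal S_*^{\ge1}$ of pointed connected spaces. The functor $\Omega_b:\mathcal S_*^{\ge1}\to\mathcal S$ is conservative and preserves sifted colimits [HA, §5.2.6]. This has two consequences.

First, both functors preserve sifted colimits. Indeed, colimits of coalgebras are computed on underlying complexes, and in simplicial degree $n$ both underlying complexes are naturally $\mathbb Z[\Omega_bX]^{\otimes n}$.

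Second, the finite wedges of circles are compact projective generators of $\mathcal S_*^{\ge1}$. So a functor that preserves sifted colimits is determined by its restriction to them [HTT, §5.5.8].

On wedges of circles, all the underlying complexes are equivalent to free abelian groups in degree zero. Such complexes form an ordinary category, which is a full symmetric monoidal subcategory of $\mathcal D$. Simplicial coalgebras in it are therefore ordinary simplicial coalgebras. The natural isomorphism on $H_0$ is thus an equivalence of the restricted functors, and it extends to the required equivalence. ∎

*Proof of Theorem C.* Put $\mathcal R(C)=|R(B_\bullet(C))|$. This functor inverts $\Omega$-quasi-isomorphisms because $B_\bullet$ does. Proposition 5.1 and Theorem B give $\mathcal R(C(S))\simeq|S|$, naturally in $S$. ∎

*Proof of Corollary D.* By definition, a map of simplicial coalgebras is an $\Omega$-quasi-isomorphism if it induces one on normalized chains. So (1) implies (3) by (5.1). Lemma 4.1 shows that (3) implies (2). Theorem C shows that (2) implies (1). ∎

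## 6. Failure without a finiteness condition

Factor the map $\mathrm{As}\to\chi$ as a cellular extension $\mathrm{As}\to\mathcal Q$ followed by a quasi-isomorphism $\mathcal Q\to\chi$, in dg operads without nullary operations. Then $\mathcal Q$ is an $E_\infty$-operad acting naturally on reduced chains and extending the Alexander–Whitney coproduct.

**Proposition 6.1.** *There are reduced Kan complexes $S\not\simeq S'$ and $\Omega$-quasi-isomorphisms $C(S)\to E\leftarrow C(S')$, with $E$ connected and degreewise free, whose reduced parts are maps of $\mathcal Q$-coalgebras.*

*Proof.* Let $\pi$ be an acyclic group with an element $t$ of infinite order, for example Higman's group [DV]. For a connected suspension $K$, let $i:\Sigma K\to B\pi\vee\Sigma K$ be the inclusion. Let $X_K$ be the cofibre of $i-t\cdot i+t^2\cdot i$. This map is a homology isomorphism, so $X_K$ is acyclic.

Right multiplication by $1-t+t^2$ on $\mathbb F_2[\pi]$ is injective and not surjective. Hence the reduced mod $2$ homology of the universal cover of $X_K$, with its Steenrod operations, is a nonempty sum of copies of $\tilde H_*(\Sigma K;\mathbb F_2)$. So $Sq^2$ distinguishes the spaces obtained from $K=\Sigma\mathbb{CP}^2$ and $K=S^3\vee S^5$. Let $S$ and $S'$ be reduced Kan models for these two spaces.

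The functor $\mathbb Z[\Omega_b-]$ to augmented associative algebras preserves colimits, and it sends $\Sigma K$ to the tensor algebra $T(M)$ on $M=\tilde{\mathbb Z}[K]$. So $\mathbb Z[\Omega_bX_K]$ is the homotopy pushout of
$$\mathbb Z\leftarrow T(M)\to\mathbb Z[\pi]\amalg T(M).$$
Since $K$ is a suspension, the second map is given on $M$ by $v\mapsto v-tvt^{-1}+t^2vt^{-2}$. The pushout thus depends only on $M$, which is $\mathbb Z[3]\oplus\mathbb Z[5]$ in both cases.

The augmented dg algebras $\Omega C(S)$ and $\Omega C(S')$ are cofibrant, so there is a quasi-isomorphism from the first to the second. Factor the resulting map $\Omega C(S)\amalg\Omega C(S')\to\Omega C(S')$ as a non-negatively graded cellular extension with target $A$, followed by a quasi-isomorphism. Let $E$ be the bar construction of $A$. Since $\Omega E\to A$ is a quasi-isomorphism, the adjoint maps $C(S)\to E\leftarrow C(S')$ are $\Omega$-quasi-isomorphisms. Also $H_*E=\mathrm{Tor}^A(\mathbb Z,\mathbb Z)=H_*S$, so $\bar E$ is contractible.

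The map $D=\bar C(S)\oplus\bar C(S')\to\bar E$ is a degreewise split injection of contractible complexes. Consider the operad of cooperations on $\bar E$ that preserve $D$. It surjects onto the coendomorphism operad of $D$, with contractible kernels $\mathrm{Hom}(\bar E/D,\bar E^{\otimes r})$. The cellular extension $\mathrm{As}\to\mathcal Q$ has the left lifting property against this surjection. A lift extends the coproduct of $\bar E$ to a $\mathcal Q$-structure restricting to the given one on $D$. ∎
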